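\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}

\def\d{\mathrm{d}}
\def\E{\mathbb{E}}
\def\DD{\mathcal{D}}
\def\PP{\mathcal{P}}
\def\UU{\mathcal{U}}
\def\KK{\mathcal{K}}
\def\ii{\mathbf{1}}
\def\eps{\varepsilon}

\newtheorem{prop}{Proposition}
\newtheorem{corol}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}

\allowdisplaybreaks

\begin{document}

\begin{center}
{\LARGE\bf A Gordon--Lewis Space of Cotype 2 That Embeds\\[5pt]
in No Banach Lattice of Finite Cotype}

\vskip 8mm
Claude. Autonomous unpublished manuscript
\end{center}

\vskip 6mm
\begin{center}
{\large\bf Abstract}
\end{center}

We construct a Banach space that has cotype 2 and the Gordon--Lewis property, but is not isomorphic to a subspace of any Banach lattice of finite cotype. The space consists of integrals against a Cauchy noise in which each jump is smoothed by a kernel whose width depends on the size of the jump. We identify its norm as that of the sum of an $L_1$-space and a Hilbert space. A stopping-time decomposition then shows that every 2-summing operator on the space, with values in any Banach space, factors through an $L_1$-space. Embeddings into lattices are ruled out by an explicit lower bound on the distortion of finite-dimensional subspaces, which also yields a reflexive example. The space of integrals embeds into $L_p$ for every $0\leq p<1$. Hence a Banach space of random variables, with the topology of convergence in probability, need not embed into any Banach lattice of finite cotype.

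\vskip 5mm
\noindent
{\bf Keywords:} Absolutely summing operator; Banach lattice; Cauchy noise; Cotype; Gordon--Lewis property; Kernel convolution

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

Many inequalities in Banach space theory are proved by placing the space inside a function space and arguing pointwise. Every Banach space is a subspace of some $C(K)$, so an embedding into a Banach lattice is informative only when the lattice is restricted. The usual restriction is finite cotype, because it makes random sums comparable to square functions \citep{Maurey1974,LT1979}. Let $\eps_1,\eps_2,\ldots$ be independent uniform signs. A real Banach space $X$ has \emph{cotype} $q$, $2\leq q<\infty$, if there is a constant $C$ such that
$$
\Big(\sum_i\|f_i\|^q\Big)^{1/q}\leq C\,\E\Big\|\sum_i\eps_if_i\Big\|
$$
for all finite families in $X$. It has \emph{finite cotype} if this holds for some $q$. One would like to recognize the subspaces of lattices of finite cotype from their linear structure alone.

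The classical tool for detecting lattice structure is due to \citet{GL1974}. An operator $v:X\to Y$ is \emph{$p$-summing} if
\begin{equation}\label{eq:summing}
\Big(\sum_i\|vf_i\|^p\Big)^{1/p}\leq C\sup_{\|f^*\|\leq1}\Big(\sum_i|f^*(f_i)|^p\Big)^{1/p}
\end{equation}
for all finite families. The least such $C$ is denoted by $\pi_p(v)$, and $\|v\|\leq\pi_2(v)\leq\pi_1(v)$. We write $\gamma_1(v)$ for the infimum of $\|A\|\|B\|$ over all operators $A:X\to L_1(\mu)$ and $B:L_1(\mu)\to Y^{**}$ with $BA=v$. The space $X$ has the \emph{Gordon--Lewis property} if $\gamma_1(v)\leq C\pi_1(v)$ for all Banach spaces $Y$ and all 1-summing $v:X\to Y$. Banach lattices have this property, and so do spaces with local unconditional structure. Its restriction to Hilbert spaces $Y$ holds for every subspace of a lattice of cotype 2; see \citet{Pisier1978,Pisier1986} and \citet[Chapter~17]{DJT1995}. This leads to the converse problem:
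\begin{quote}
\emph{Is every Banach space with cotype 2 and the Gordon--Lewis property isomorphic to a subspace of a Banach lattice of cotype 2, or at least of finite cotype?}
\end{quote}

We know of no earlier answer. \citet{FJT1975} obtained an embedding into a lattice of finite cotype under the stronger assumption of local unconditional structure. \citet{JLS1980} showed that this assumption is strictly stronger than the Gordon--Lewis property, but their example, the Kalton--Peck space, does not have cotype 2. The cotype 2 examples of \citet{Ketonen1981} are subspaces of $L_p$, $1\leq p<2$. The trace class has cotype 2 and embeds into no lattice of finite cotype \citep{Pisier1978}, but it fails the Gordon--Lewis property. The closest positive result is that of \citet{CN2001}, who characterized the Gordon--Lewis property and its variants through embeddings into lattices. Their characterization does not control the cotype of the lattice.

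In this paper, we show that the answer is negative. Our space is spanned by random sums
\begin{equation}\label{eq:intro}
Z(f)=\sum_i z_i\int_0^1\kappa_{z_i}(x_i,x)f(s_i,x)\,\d x,
\end{equation}
where $z_i$ and $(s_i,x_i)$ are the sizes and locations of the small jumps of a Cauchy noise on the unit square, and $\kappa_z$ is an averaging kernel of width about $|z|^{1/2}$. The use of infinitely divisible laws to represent Orlicz-type spaces goes back to \citet{BDC1969}; see also \citet{RR1989}. Here the kernel depends on the jump, so that a fine oscillation of $f$ is measured in an $L_1$-norm when it is tall and in a Hilbert norm when it is low. We show that a lattice of finite cotype cannot accommodate many different transition heights at once.

The representation \eqref{eq:intro} also connects the problem with a question of \citet{Kwapien1970}, who asked whether every Banach subspace of $L_0$ embeds into $L_1$; see \citet{Kalton1985}, \citet{Koldobsky1996} and \citet{AKR2018}. Our example shows that the answer is negative even if $L_1$ is replaced by an arbitrary lattice of finite cotype and the space is assumed to have the Gordon--Lewis property.

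Section~\ref{sec:constr} defines the space and derives its cotype from \eqref{eq:intro}. Section~\ref{sec:main} contains the factorization theorem, the distortion bound and the solution of the problem (Corollary~\ref{cor:main}). Section~\ref{sec:conc} discusses what remains open. The proofs are in the Appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction}\label{sec:constr}

\subsection{The norm and its modular}

Let $\Omega=[0,1)^2$, with points $(s,x)$. Integrals, the norms $\|\cdot\|_1$ and $\|\cdot\|_2$, and the inner product $\langle\cdot,\cdot\rangle$ refer to Lebesgue measure on $\Omega$, and $|S|$ is the measure of a set $S$. For $k\geq0$, let $I_k(x)$ be the dyadic interval of length $2^{-k}$ that contains $x$, and put
$$
E_kf(s,x)=2^k\int_{I_k(x)}f(s,x')\,\d x'.
$$
The operators $E_k$ are the conditional expectations of an increasing filtration. Let $\DD_n$ be the space of functions that are constant on each rectangle of the grid with mesh $4^{-n}$ in $s$ and $2^{-n}$ in $x$, and let $\DD=\bigcup_n\DD_n$. For $f\in\DD$, define
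\begin{equation}\label{eq:norm}
Q(f)=\sum_{k\geq0}4^{-k}\|E_kf\|_2^2,\qquad
\|f\|=\inf\big\{\|a\|_1+Q(b)^{1/2}:\ f=a+b,\ a,b\in\DD\big\}.
\end{equation}
In terms of the martingale differences $\Delta_0=E_0$ and $\Delta_k=E_k-E_{k-1}$, orthogonality gives
\begin{equation}\label{eq:Qdiff}
Q(f)=\frac43\sum_{k\geq0}4^{-k}\|\Delta_kf\|_2^2.
\end{equation}
The first result compares the infimum in \eqref{eq:norm} with the explicit, non-convex functional
$$
\psi(f)=\sum_{k\geq0}\int_\Omega\min\big\{4^k,\ 4^{-k}(E_kf)^2\big\}.
$$

\begin{prop}[Comparison of the norm with $\psi$]\label{prop:modular}\rm
For every $f\in\DD$,
$$
\psi(f)\leq8\|f\|+2\|f\|^2,\qquad \|f\|\leq6\psi(f)+\{67\psi(f)\}^{1/2}.
$$
In particular, $\psi(f)\leq10\|f\|$ if $\|f\|\leq1$, and $\psi(f)\geq1/100$ if $\|f\|\geq1$.
\end{prop}

The proof is in the spirit of the weak-type and thresholding estimates of \citet{CDPX1999} and \citet{CDDD2003} for functions of bounded variation, although it does not use them. Since $\psi(f)>0$ for $f\neq0$, formula \eqref{eq:norm} defines a norm. We denote by $X$ the completion of $(\DD,\|\cdot\|)$, and by $X_n$ its subspace $\DD_n$, which has dimension $8^n$. The conditional expectation onto $\DD_n$ commutes with every $E_k$, so it increases neither $\|\cdot\|_1$ nor $Q$. For $f\in\DD_n$, the infimum in \eqref{eq:norm} may therefore be taken over $a,b\in\DD_n$.

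\subsection{Representation by smoothed Cauchy noise}

Let $\{(s_i,x_i,z_i)\}$ be a Poisson process on $\Omega\times\{0<|z|\leq1\}$ with intensity $z^{-2}\,\d s\,\d x\,\d z$. The precise form of \eqref{eq:intro} is
\begin{equation}\label{eq:Z}
Z(f)=\sum_{k\geq0}\ \sum_{i:\,4^{-k-1}<|z_i|\leq4^{-k}}z_i\,E_kf(s_i,x_i),\qquad f\in\DD.
\end{equation}
The inner sums are finite, independent and centered, and the $k$-th has variance $\frac32\,4^{-k}\|E_kf\|_2^2$. Thus the series converges almost surely and in mean square, and $Z$ is linear. We write $L_p$ for the Lebesgue spaces of the underlying probability space, with $L_0$ carrying the topology of convergence in probability.

\begin{prop}[Embedding into $L_p$, $p<1$]\label{prop:Lp}\rm
For each $0<p<1$ there are constants $0<c_p\leq C_p<\infty$ such that
$$
c_p\|f\|\leq\{\E|Z(f)|^p\}^{1/p}\leq C_p\|f\|,\qquad f\in\DD.
$$
The map $Z$ extends to an isomorphism of $X$ onto a closed subspace of $L_p$ for every $0\leq p<1$.
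\end{prop}

\begin{corol}[Cotype]\label{cor:cotype}\rm
The space $X$ has cotype 2.
\end{corol}

\subsection{Special cases}

Two families of functions illustrate the roles of the two terms in \eqref{eq:norm}.

\begin{example}[Functions of $s$ alone]\rm
Since $Q(b)^{1/2}\geq\|E_0b\|_1$, we always have $\|E_0f\|_1\leq\|f\|\leq\|f\|_1$. If $f$ does not depend on $x$, then $E_0f=f$. Hence $X$ contains $L_1[0,1]$ isometrically.
\end{example}

\begin{example}[Oscillating spikes]\label{ex:spikes}\rm
Let $r_1,r_2,\ldots$ be the Rademacher functions of $x$, so that $E_jr_l=r_l$ for $j\geq l$ and $E_jr_l=0$ for $j<l$. Let $k\geq1$, and let $\sigma\in\DD$ be a function of $s$ that has modulus $4^k$ on a set of measure $4^{-k}$ and vanishes elsewhere. Then $\|\sigma r_l\|\leq\|\sigma r_l\|_1=1$ for every $l$. The $k$-th term of $\psi(\sigma r_k)$ equals 1, while $Q(\sigma r_l)=\frac43\,4^{k-l}$ by \eqref{eq:Qdiff}. Proposition~\ref{prop:modular} and \eqref{eq:norm} give
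\begin{equation}\label{eq:spikes}
\|\sigma r_k\|\geq\frac1{10},\qquad \|\sigma r_l\|\leq2\cdot2^{k-l}\quad(l>k).
\end{equation}
At height $4^k$, the norm therefore detects the oscillation $r_k$ and almost ignores much finer ones.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Factorization and embedding}\label{sec:main}

\subsection{The Gordon--Lewis property}

On a space with an unconditional basis, a 1-summing operator is factored through $\ell_1$ by weighting the coordinates. For $X$, we let the basis depend on the operator. It consists of the indicators of the cells of a stopping-time partition, together with the Haar functions supported inside those cells.

\begin{prop}[Factorization of summing operators]\label{prop:GL}\rm
Let $Y$ be a Banach space. Every operator $v:X_n\to Y$ can be written as $v=BA$, where $A:X_n\to\ell_1^{8^n}$ and $B:\ell_1^{8^n}\to Y$ satisfy $\|A\|\leq8\pi_2(v)$ and $\|B\|\leq1$. Consequently, $\gamma_1(v)\leq8\pi_2(v)$ for every 2-summing $v:X\to Y$, and $X$ has the Gordon--Lewis property.
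\end{prop}

\subsection{Embeddings into Banach lattices}

We use two standard facts \citep[Sections~1.d and~1.f]{LT1979}. A Banach lattice $L$ of finite cotype is $q$-concave for some $q<\infty$, and it then satisfies Maurey's form of Khintchine's inequality \citep[Theorem~1.d.6]{LT1979}. In particular, there are $1\leq q<\infty$ and $M\geq1$ such that, for all finite families $y_i\in L$ and $0\leq z_k\in L$,
\begin{align}
\Big(\sum_k\|z_k\|^q\Big)^{1/q}&\leq M\Big\|\sum_kz_k\Big\|,\label{eq:concave}\\
\E\Big\|\sum_i\eps_iy_i\Big\|&\leq M\Big\|\Big(\sum_i|y_i|^2\Big)^{1/2}\Big\|.\label{eq:maurey}
\end{align}

\begin{prop}[Distortion in lattices of finite cotype]\label{prop:lattice}\rm
Let $L$ be a Banach lattice satisfying \eqref{eq:concave} and \eqref{eq:maurey}, and let $u:X_n\to L$ be linear, with $\|f\|\leq\|uf\|\leq D\|f\|$ for all $f\in X_n$. Then
$$
\lfloor n/\ell\rfloor\leq(200M^3D^2)^q,\qquad\text{where }\ \ell=\lceil\log_2(800M^2D^2)\rceil.
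$$
In particular, $D\geq c\,(n/\log n)^{1/(2q)}$ for $n\geq2$, where $c>0$ depends only on $q$ and $M$.
\end{prop}

The mechanism is as follows. On a thin strip of $\Omega$, all the Rademacher functions are signed averages of the same indicators, so their images in $L$ have a common majorant of bounded norm. On the other hand, \eqref{eq:spikes} forces the image of each of them, on average over the strips, to exceed the images of all much finer ones by a definite amount. These excesses add up to at most the majorant, and \eqref{eq:concave} limits their number.

Combining the preceding results, we obtain the solution of the problem stated in the Introduction.

\begin{corol}[Main result]\label{cor:main}\rm
The separable Banach space $X$ has cotype 2 and the Gordon--Lewis property, and it embeds into $L_p$ for every $0\leq p<1$. It is not isomorphic to a subspace of any Banach lattice of finite cotype.
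\end{corol}

Because the obstruction is finite-dimensional, reflexivity does not remove it.

\begin{corol}[A reflexive example]\label{cor:reflexive}\rm
The separable reflexive space $W=(\bigoplus_nX_n)_{\ell_2}$ has cotype 2 and the Gordon--Lewis property. It is not isomorphic to a subspace of any Banach lattice of finite cotype.
\end{corol}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding Remarks}\label{sec:conc}

We have shown that cotype 2 and the Gordon--Lewis property do not force a Banach space into a lattice of finite cotype. In the embedding theorem of \citet{FJT1975}, local unconditional structure therefore cannot be weakened to the Gordon--Lewis property, even for reflexive spaces of cotype 2. In our example each summing operator admits a suitable system of coordinates, but the system has to change with the operator.

Two points are left open. First, we do not claim that the rate in Proposition~\ref{prop:lattice} is sharp. Second, both $X$ and $W$ contain the spaces $\ell_1^m$ uniformly, so neither is superreflexive. We do not know whether a superreflexive space with cotype 2 and the Gordon--Lewis property must embed into a lattice of finite cotype.

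%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Proofs}

We repeatedly use the inequality
\begin{equation}\label{eq:min}
\min\{t,(\alpha+\beta)^2\}\leq2\min(t,\alpha^2)+2\min(t,\beta^2),\qquad t\geq0,
\end{equation}
which implies $\psi(a+b)\leq2\psi(a)+2\psi(b)$.

\begin{lemma}[Upper bound on $L_1$]\label{lem:upper}\rm
For every $a\in\DD$, $\psi(a)\leq4\|a\|_1$.
\end{lemma}

\noindent\emph{Proof:}
Since $|E_ka|\leq E_k|a|$, we may assume that $a\geq0$. Put $\rho_k=4^{-k}E_ka$. At each point, $E_ka$ is the mean of two nonnegative numbers, one of which is $E_{k+1}a$. Hence $\rho_{k+1}\leq\rho_k/2$. For each fixed $j\in\mathbb Z$, the sets $S_{k,j}=\{2^j<\rho_k\leq2^{j+1}\}$, $k\geq0$, are therefore disjoint. As $S_{k,j}$ is determined by $E_ka$,
$$
\sum_{k\geq0}\int_{S_{k,j}}E_ka=\sum_{k\geq0}\int_{S_{k,j}}a\leq\|a\|_1.
$$
The $k$-th integrand of $\psi(a)$ equals $\min(\rho_k^{-1},\rho_k)\,E_ka$ where $\rho_k>0$, and it vanishes elsewhere. It follows that
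$$
\psi(a)\leq\Big(\sum_{j\geq0}2^{-j}+\sum_{j<0}2^{j+1}\Big)\|a\|_1=4\|a\|_1.\eqno\Box
$$

\begin{lemma}[Decomposition by successive truncation]\label{lem:lower}\rm
Every $f\in\DD$ can be written as $f=a+b$ with $a,b\in\DD$, $\|a\|_1\leq6\psi(f)$ and $Q(b)\leq67\psi(f)$.
\end{lemma}

\noindent\emph{Proof:}
Choose $n$ with $f\in\DD_n$ and $|f|\leq4^n$. Set $g_n=f$ and, for $k=n-1,\ldots,0$,
$$
g_k=\max\{-4^k,\min(4^k,E_kg_{k+1})\},\qquad a_k=E_kg_{k+1}-g_k.
$$
Then $|g_k|\leq4^k$ and $|a_k|\leq3\cdot4^k$. The errors $e_k=E_kf-g_k$ satisfy
\begin{equation}\label{eq:errors}
e_n=0,\qquad e_k=E_ke_{k+1}+a_k.
\end{equation}

Let $S_k=\{|E_kf|>4^k\}$, so that $\sum_k4^k|S_k|\leq\psi(f)$. Consider a point outside $S_k$. If $a_k>0$ there, then $g_k=4^k$ and $e_k\leq0$. If $a_k<0$, then $g_k=-4^k$ and $e_k\geq0$. In all cases,
$$
|e_k|+|a_k|=|e_k-a_k|=|E_ke_{k+1}|\qquad\text{outside }S_k.
$$
On $S_k$, \eqref{eq:errors} gives $|e_k|+|a_k|\leq|E_ke_{k+1}|+6\cdot4^k$. Integrating, we find $\|e_k\|_1+\|a_k\|_1\leq\|e_{k+1}\|_1+6\cdot4^k|S_k|$. We sum over $k$ and obtain, for $a=\sum_{k<n}a_k$ and $\bar a=\sum_{k<n}|a_k|$,
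$$
\|a\|_1\leq\|\bar a\|_1\leq6\psi(f).
$$

The remainder is
$$
b=f-a=g_0+\sum_{k=1}^n(g_k-E_{k-1}g_k).
$$
Since $E_kg_k=g_k$, this is the martingale difference expansion of $b$, and $\|\Delta_kb\|_2\leq\|g_k\|_2$ for $k\leq n$. By \eqref{eq:errors}, $|e_k|\leq E_k\bar a$, so that $|g_k|\leq\min(4^k,|E_kf|+E_k\bar a)$. Now \eqref{eq:Qdiff}, \eqref{eq:min} and Lemma~\ref{lem:upper} yield
$$
Q(b)\leq\frac43\sum_{k=0}^n4^{-k}\|g_k\|_2^2\leq\frac43\{2\psi(f)+2\psi(\bar a)\}\leq\frac43(2+48)\psi(f)\leq67\psi(f).\eqno\Box
$$

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:modular}:}
Clearly $\psi(b)\leq Q(b)$. If $f=a+b$ and $t=\|a\|_1+Q(b)^{1/2}$, then Lemma~\ref{lem:upper} gives $\psi(f)\leq8\|a\|_1+2Q(b)\leq8t+2t^2$. Taking the infimum proves the first inequality. The second follows from Lemma~\ref{lem:lower}. For the last assertion, note that $0.06+0.67^{1/2}<1$. \hfill$\Box$

\medskip
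\noindent\emph{Proof of Proposition~\ref{prop:Lp}:}
By the exponential formula for Poisson processes and the substitution $z\mapsto4^{-k}z$ in the $k$-th term of \eqref{eq:Z}, we have $\E e^{\mathrm iZ(f)}=e^{-\Lambda(f)}$, where
$$
\Lambda(f)=2\sum_{k\geq0}4^k\int_\Omega\lambda(4^{-k}E_kf),\qquad
\lambda(t)=\int_{1/4}^1\frac{1-\cos(tz)}{z^2}\,\d z.
$$
The function $\lambda$ is even, continuous and positive away from 0. Moreover, $\lambda(t)\sim3t^2/8$ as $t\to0$ and $\lambda(t)\to3$ as $t\to\infty$. It is therefore comparable to $\min(1,t^2)$, and there are absolute constants $c,C>0$ with $c\psi\leq\Lambda\leq C\psi$.

Let $\|f\|=1$. By Proposition~\ref{prop:modular}, $\Lambda(\theta f)\leq10C|\theta|$ for $|\theta|\leq1$. The truncation inequality for characteristic functions gives, for $t\geq2$,
$$
\Pr\{|Z(f)|>t\}\leq\frac t2\int_{-2/t}^{2/t}\big\{1-e^{-\Lambda(\theta f)}\big\}\,\d\theta\leq\frac{20C}t.
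$$
Integrating this tail bound proves the upper estimate for every $0<p<1$. Next, $1-\cos t\leq2\min(1,|t|)$, so Proposition~\ref{prop:modular} shows that
\begin{equation}\label{eq:L0}
\E\min\{1,|Z(f)|\}\geq\tfrac12\big(1-e^{-c/100}\big)\qquad\text{whenever }\|f\|\geq1.
\end{equation}
Since $\min(1,|t|)\leq|t|^p$, this proves the lower estimate. By \eqref{eq:L0} and scaling, $Z(f_m)\to0$ in probability implies $\|f_m\|\to0$, and the converse follows from the upper estimate. Thus $Z$ is a linear homeomorphism onto its image in $L_p$, $0\leq p<1$. These spaces are complete, so $Z$ extends as claimed. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary~\ref{cor:cotype}:}
Take $p=1/2$ and write $Z_i=Z(f_i)$. The reverse Minkowski inequality for nonnegative functions in $L_{p/2}$, followed by Khintchine's inequality with exponent $p$ and Fubini's theorem, gives
$$
\Big(\sum_i\|Z_i\|_{L_p}^2\Big)^{1/2}\leq\Big\|\Big(\sum_iZ_i^2\Big)^{1/2}\Big\|_{L_p}
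\leq C\Big(\E_\eps\Big\|\sum_i\eps_iZ_i\Big\|_{L_p}^p\Big)^{1/p}\leq C\,\E_\eps\Big\|\sum_i\eps_iZ_i\Big\|_{L_p}.
$$
It remains to apply Proposition~\ref{prop:Lp} on both sides. \hfill$\Box$

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:GL}:}
Let $v:X_n\to Y$. By homogeneity we may assume that $\pi_2(v)=1$. A \emph{cell of level $k$}, $0\leq k\leq n$, is a rectangle $C=R\times I$, where $R$ and $I$ are dyadic intervals of lengths $4^{-n}$ and $2^{-k}$. We denote its level by $k(C)$. A cell of level $k<n$ is the union of two cells of level $k+1$, its children. Let $h_C$ be the function equal to $1$ on the first child, $-1$ on the second and $0$ elsewhere, and put
$$
w_C=\|vh_C\|/|C|.
$$

We first bound these weights. The functions $h_C$ are orthogonal in $L_2(\Omega)$, and $\Delta_{k(C)+1}h_C=h_C$. By \eqref{eq:Qdiff}, they are also orthogonal for $Q$, with $Q(h_C)=4^{-k(C)}|C|/3$, and Bessel's inequality gives
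\begin{equation}\label{eq:bessel}
\sum_{k(C)<n}4^{-k(C)}\frac{\langle b,h_C\rangle^2}{|C|}\leq3Q(b),\qquad b\in\DD_n.
\end{equation}
The vectors $f_C=2^{k(C)}|C|^{-1/2}h_C$ satisfy $\|\sum t_Cf_C\|^2\leq Q(\sum t_Cf_C)=\frac13\sum t_C^2$. For this family, the supremum in \eqref{eq:summing} with $p=2$ is thus at most $3^{-1/2}$. Hence
\begin{equation}\label{eq:weights}
\sum_{k(C)<n}4^{k(C)}|C|\,w_C^2=\sum_{k(C)<n}\|vf_C\|^2\leq\frac13.
\end{equation}

Next we choose the partition. Call a cell $C$ \emph{marked} if it contains a cell $C'$, possibly $C$ itself, with
$$
k(C')<n,\qquad w_{C'}>2^{-j/4},\qquad\text{where }j=k(C')-k(C).
$$
For such a pair, $|C|=2^j|C'|$, and so
$$
4^{k(C)}|C|=2^{-j}\,4^{k(C')}|C'|\leq2^{-j/2}\,4^{k(C')}|C'|\,w_{C'}^2.
$$
The cell $C$ is determined by $C'$ and $j$. Therefore \eqref{eq:weights} implies
$$
\sum_{C\text{ marked}}4^{k(C)}|C|\leq\frac13\sum_{j\geq0}2^{-j/2}<2.
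$$
Cells of level $n$ are unmarked, and every cell containing a marked cell is marked. Let $\PP$ be the family of maximal unmarked cells, which is a partition of $\Omega$. Each member of $\PP$ either has level 0 or is a child of a marked cell, whence
\begin{equation}\label{eq:partition}
\sum_{C\in\PP}4^{k(C)}|C|\leq1+4\cdot2=9.
\end{equation}
Let $\UU$ be the family of unmarked cells of level less than $n$. These are exactly the cells of level less than $n$ that lie in a member of $\PP$. The member of $\PP$ containing a given point $\omega$ is unmarked, so
\begin{equation}\label{eq:chain}
\sum_{C\in\UU:\ \omega\in C}w_C\leq\sum_{j\geq0}2^{-j/4}<7,\qquad\omega\in\Omega.
\end{equation}

We can now factor $v$. The functions $\ii_C$, $C\in\PP$, and $h_C$, $C\in\UU$, form an $L_2$-orthogonal basis of $\DD_n$. Define $A:X_n\to\ell_1(\PP)\oplus_1\ell_1(\UU)=\ell_1^{8^n}$ and $B:\ell_1^{8^n}\to Y$ by
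\begin{align*}
Af&=\Big(\big(\langle f,\ii_C\rangle\big)_{C\in\PP},\ \big(w_C\langle f,h_C\rangle\big)_{C\in\UU}\Big),\\
B(\alpha,\beta)&=\sum_{C\in\PP}\alpha_C\frac{v\ii_C}{|C|}+\sum_{C\in\UU}\beta_C\frac{vh_C}{\|vh_C\|},
\end{align*}
with $0/0=0$. Expanding $f$ in the basis shows that $BA=v$. Since $\|v\ii_C\|\leq\|\ii_C\|\leq|C|$, we have $\|B\|\leq1$. For $a\in\DD_n$, \eqref{eq:chain} gives $\|Aa\|\leq(1+7)\|a\|_1$. For $b\in\DD_n$, the function $E_{k(C)}b$ equals $\langle b,\ii_C\rangle/|C|$ on $C$. The Cauchy--Schwarz inequality, with \eqref{eq:partition} in the first line and \eqref{eq:bessel}--\eqref{eq:weights} in the second, gives
\begin{align*}
\sum_{C\in\PP}|\langle b,\ii_C\rangle|&\leq\Big(\sum_{C\in\PP}4^{k(C)}|C|\Big)^{1/2}\Big(\sum_{C\in\PP}4^{-k(C)}\int_C(E_{k(C)}b)^2\Big)^{1/2}\leq3Q(b)^{1/2},\\
\sum_{C\in\UU}w_C|\langle b,h_C\rangle|&\leq3^{-1/2}\{3Q(b)\}^{1/2}=Q(b)^{1/2}.
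\end{align*}
Thus $\|A(a+b)\|\leq8\|a\|_1+4Q(b)^{1/2}$, and $\|A\|\leq8$. This proves the first assertion.

Finally, let $v:X\to Y$ be 2-summing, and factor its restriction to $X_n$ as $B_nA_n$, with $\|A_n\|\leq8\pi_2(v)$ and $\|B_n\|\leq1$. Fix a free ultrafilter on $\mathbb N$. The ultraproduct of the spaces $\ell_1^{8^n}$ is isometric to a space $L_1(\mu)$ \citep[Chapter~8]{DJT1995}. For $f\in\DD$, the vector $A_nf$ is defined for all large $n$. Hence $Af=(A_nf)_n$ defines a linear map into the ultraproduct, which extends to $X$ with norm at most $8\pi_2(v)$. Let $B(\xi_n)_n$ be the weak-$*$ limit in $Y^{**}$ of $B_n\xi_n$ along the ultrafilter. Then $\|B\|\leq1$, and $BA=v$ on $\DD$ and hence on $X$. \hfill$\Box$

\medskip
\noindent\emph{Proof of Proposition~\ref{prop:lattice}:}
An inequality between continuous, positively 1-homogeneous functions of finitely many real variables remains valid in every Banach lattice \citep[Theorem~1.d.1]{LT1979}, and we use this without further comment. Put
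$$
K=\lfloor n/\ell\rfloor,\qquad\KK=\{\ell,2\ell,\ldots,K\ell\},\qquad\delta=\frac1{200M^2D},
$$
so that $4D2^{-\ell}\leq\delta$. We may assume that $K\geq1$. Let $R_1,\ldots,R_N$, $N=4^n$, be the dyadic intervals of length $1/N$, and set
$$
y_{k,i}=u\{N\ii_{R_i}(s)\,r_k(x)\},\qquad k\in\KK,\quad1\leq i\leq N.
$$
Since $\|\cdot\|\leq\|\cdot\|_1$, we have $\|y_{k,i}\|\leq D$. For the same reason, with $I$ ranging over the dyadic intervals of length $2^{-n}$,
\begin{equation}\label{eq:majorant}
\max_{k\in\KK}|y_{k,i}|\leq F_i:=\sum_I|u(N\ii_{R_i\times I})|,\qquad\|F_i\|\leq D.
\end{equation}

Fix $k\in\KK$ and a set $G$ of $m=4^{n-k}$ indices $i$. For any choice of signs, the function $\sigma=m^{-1}\sum_{i\in G}\eps_iN\ii_{R_i}$ is as in Example~\ref{ex:spikes}. By \eqref{eq:spikes},
\begin{equation}\label{eq:signs}
\Big\|\sum_{i\in G}\eps_iy_{k,i}\Big\|\geq\frac m{10},\qquad
\Big\|\sum_{i\in G}\eps_iy_{l,i}\Big\|\leq2D2^{k-l}m\quad(l\in\KK,\ l>k).
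\end{equation}
For every $t>0$ we have $2(\sum|y_i|^2)^{1/2}\leq t\max|y_i|+t^{-1}\sum|y_i|$. Taking norms, optimizing over $t$ and using \eqref{eq:maurey}, we deduce from the first inequality in \eqref{eq:signs} that
$$
\frac m{10}\leq M\Big\|\max_{i\in G}|y_{k,i}|\Big\|^{1/2}(Dm)^{1/2}.
$$
Equivalently,
\begin{equation}\label{eq:large}
\Big\|\max_{i\in G}|y_{k,i}|\Big\|\geq2\delta m.
\end{equation}
On the other hand, $\max_{i\in G}|y_{l,i}|\leq\E|\sum_{i\in G}\eps_iy_{l,i}|$. The second inequality in \eqref{eq:signs} therefore gives
\begin{equation}\label{eq:small}
\sum_{l\in\KK,\ l>k}\Big\|\max_{i\in G}|y_{l,i}|\Big\|\leq2Dm\sum_{j\geq1}2^{-j\ell}\leq\delta m.
\end{equation}

Define the nonnegative elements
$$
z_{k,i}=\max_{l\in\KK,\ l\geq k}|y_{l,i}|-\max_{l\in\KK,\ l>k}|y_{l,i}|,
$$
where an empty maximum is 0. Then $|y_{k,i}|\leq z_{k,i}+\sum_{l\in\KK,\,l>k}|y_{l,i}|$, and hence
$$
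\max_{i\in G}|y_{k,i}|\leq\sum_{i\in G}z_{k,i}+\sum_{l\in\KK,\ l>k}\ \max_{i\in G}|y_{l,i}|.
$$
By \eqref{eq:large} and \eqref{eq:small}, $\sum_{i\in G}\|z_{k,i}\|\geq\delta m$. Partitioning $\{1,\ldots,N\}$ into sets of size $m$, we obtain
\begin{equation}\label{eq:rows}
\sum_{i=1}^N\|z_{k,i}\|\geq\delta N,\qquad k\in\KK.
\end{equation}
For fixed $i$, the sum $\sum_{k\in\KK}z_{k,i}$ telescopes to $\max_{k\in\KK}|y_{k,i}|$. H\"older's inequality, \eqref{eq:concave} and \eqref{eq:majorant} give
\begin{equation}\label{eq:columns}
\sum_{k\in\KK}\|z_{k,i}\|\leq K^{1-1/q}MD,\qquad1\leq i\leq N.
\end{equation}
Summing \eqref{eq:rows} over $k$ and \eqref{eq:columns} over $i$ shows that $\delta K\leq K^{1-1/q}MD$, that is, $K\leq(200M^3D^2)^q$.

For the last assertion, we may assume that $D\leq n$. Then $\ell$ is at most $\log n$ times a constant depending on $M$, and the claim follows from $n<\ell(K+1)\leq2\ell(200M^3D^2)^q$. \hfill$\Box$

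\medskip
\noindent\emph{Proof of Corollary~\ref{cor:main}:}
The positive assertions are Proposition~\ref{prop:Lp}, Corollary~\ref{cor:cotype} and Proposition~\ref{prop:GL}. An embedding of $X$ into a lattice of finite cotype would restrict to embeddings of all the $X_n$ with the same $q$, $M$ and $D$. This contradicts Proposition~\ref{prop:lattice} for large $n$. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary~\ref{cor:reflexive}:}
An $\ell_2$-sum of a sequence of finite-dimensional spaces is separable and reflexive. By Corollary~\ref{cor:cotype}, the inequality $\sum_i\|f_i\|^2\leq C^2\,\E\|\sum_i\eps_if_i\|^2$ holds in all the $X_n$ with the same $C$. It therefore holds in $W$, which has cotype 2 by Kahane's inequality. Since $W$ contains every $X_n$, Proposition~\ref{prop:lattice} rules out an embedding into a lattice of finite cotype.

Let $v:W\to Y$ be 2-summing, and let $v_n$ be its restriction to $X_n$. In each of finitely many $X_n$, take a finite family for which the supremum in \eqref{eq:summing}, with $p=2$, is at most 1. The union of these families has the same property in $W$. Hence $\sum_n\pi_2(v_n)^2\leq\pi_2(v)^2$. Factor $v_n=B_nA_n$ as in Proposition~\ref{prop:GL}. The operator $A(f_n)_n=(A_nf_n)_n$ maps $W$ into $(\bigoplus_n\ell_1^{8^n})_{\ell_1}=\ell_1$, and the Cauchy--Schwarz inequality gives $\|A\|\leq8\pi_2(v)$. The operator $B(\xi_n)_n=\sum_nB_n\xi_n$ has norm at most 1, and $BA=v$. Thus $\gamma_1(v)\leq8\pi_2(v)$, and $W$ has the Gordon--Lewis property. \hfill$\Box$

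%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem[Andoni et al.(2018)]{AKR2018}
Andoni, A., Krauthgamer, R., Razenshteyn, I., 2018. Sketching and embedding are equivalent for norms. SIAM Journal on Computing 47, 890--916.

\bibitem[Bretagnolle and Dacunha-Castelle(1969)]{BDC1969}
Bretagnolle, J., Dacunha-Castelle, D., 1969. Application de l'\'etude de certaines formes lin\'eaires al\'eatoires au plongement d'espaces de Banach dans des espaces $L^p$. Annales Scientifiques de l'\'Ecole Normale Sup\'erieure 2, 437--480.

\bibitem[Casazza and Nielsen(2001)]{CN2001}
Casazza, P.G., Nielsen, N.J., 2001. Embeddings of Banach spaces into Banach lattices and the Gordon--Lewis property. Positivity 5, 297--321.

\bibitem[Cohen et al.(2003)]{CDDD2003}
Cohen, A., Dahmen, W., Daubechies, I., DeVore, R., 2003. Harmonic analysis of the space BV. Revista Matem\'atica Iberoamericana 19, 235--263.

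\bibitem[Cohen et al.(1999)]{CDPX1999}
Cohen, A., DeVore, R., Petrushev, P., Xu, H., 1999. Nonlinear approximation and the space $BV(\mathbb R^2)$. American Journal of Mathematics 121, 587--628.

\bibitem[Diestel et al.(1995)]{DJT1995}
Diestel, J., Jarchow, H., Tonge, A., 1995. Absolutely Summing Operators. Cambridge University Press, Cambridge.

\bibitem[Figiel et al.(1975)]{FJT1975}
Figiel, T., Johnson, W.B., Tzafriri, L., 1975. On Banach lattices and spaces having local unconditional structure, with applications to Lorentz function spaces. Journal of Approximation Theory 13, 395--412.

\bibitem[Gordon and Lewis(1974)]{GL1974}
Gordon, Y., Lewis, D.R., 1974. Absolutely summing operators and local unconditional structures. Acta Mathematica 133, 27--48.

\bibitem[Johnson et al.(1980)]{JLS1980}
Johnson, W.B., Lindenstrauss, J., Schechtman, G., 1980. On the relation between several notions of unconditional structure. Israel Journal of Mathematics 37, 120--129.

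\bibitem[Kalton(1985)]{Kalton1985}
Kalton, N.J., 1985. Banach spaces embedding into $L_0$. Israel Journal of Mathematics 52, 305--319.

\bibitem[Ketonen(1981)]{Ketonen1981}
Ketonen, T., 1981. On unconditionality in $L_p$ spaces. Annales Academiae Scientiarum Fennicae, Series A I, Mathematica Dissertationes 35.

\bibitem[Koldobsky(1996)]{Koldobsky1996}
Koldobsky, A., 1996. A Banach subspace of $L_{1/2}$ which does not embed in $L_1$ (isometric version). Proceedings of the American Mathematical Society 124, 155--160.

\bibitem[Kwapie\'n(1970)]{Kwapien1970}
Kwapie\'n, S., 1970. Problem 3. Studia Mathematica 38, 469.

\bibitem[Lindenstrauss and Tzafriri(1979)]{LT1979}
Lindenstrauss, J., Tzafriri, L., 1979. Classical Banach Spaces II: Function Spaces. Springer, Berlin.

\bibitem[Maurey(1974)]{Maurey1974}
Maurey, B., 1974. Type et cotype dans les espaces munis de structures locales inconditionnelles. S\'eminaire Maurey--Schwartz 1973--1974, Expos\'es 24--25, \'Ecole Polytechnique, Paris.

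\bibitem[Pisier(1978)]{Pisier1978}
Pisier, G., 1978. Some results on Banach spaces without local unconditional structure. Compositio Mathematica 37, 3--19.

\bibitem[Pisier(1986)]{Pisier1986}
Pisier, G., 1986. Factorization of Linear Operators and Geometry of Banach Spaces. American Mathematical Society, Providence.

\bibitem[Rajput and Rosi\'nski(1989)]{RR1989}
Rajput, B.S., Rosi\'nski, J., 1989. Spectral representations of infinitely divisible processes. Probability Theory and Related Fields 82, 451--487.

\end{thebibliography}

\end{document}
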